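\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\def\Fr{\mathrm{Fr}}
\def\Fp{\mathbf F_p}
\def\bA{\mathbf A}
\def\bP{\mathbf P}
\def\bT{\mathbf T}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\ga{\mathfrak a}
\def\gb{\mathfrak b}
\def\gd{\mathfrak d}
\def\gp{\mathfrak p}

\begin{document}

\title[Alterations of quasi-excellent schemes]{Tubes and $p$-alterations of quasi-excellent schemes of characteristic $p$}
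\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the resolvability hypothesis from Temkin's $p$-alteration theorem in characteristic $p$. Every integral separated quasi-excellent $\Fp$-scheme of finite dimension has a regular projective alteration that is separable and of $p$-power degree. If the scheme has an ample line bundle, the alteration can be taken finite and flat over the regular locus. The key step is a tube theorem: a subscheme is resolved by any translation-equivariant principalization of an ideal defining a thin tube around it. We construct such principalizations using stacks with finite stabilizers, and then return to schemes by taking multisections of $p$-power degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We begin by recalling which schemes are known to have regular alterations.

\subsubsection{Schemes over a base of small dimension}
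De Jong \cite{dJ} constructed regular alterations of varieties and of schemes of finite type over excellent curves. Gabber showed that the degree can be made prime to a given invertible prime, see \cite[Exp.~X]{ILO}. Temkin \cite{T17} excluded all invertible primes at once. In characteristic $p$ this gives a {\em $p$-alteration}, that is, an alteration whose degree is a power of $p$.

Temkin's main theorem \cite[Theorem~4.3.1]{T17} is conditional. Call an $\Fp$-scheme $S$ {\em universally $p$-resolvable} if every alteration of $S$ has a regular $p$-alteration on which a prescribed nowhere dense closed subset becomes a simple normal crossings (snc) divisor. The theorem transfers this property from a quasi-excellent (qe) scheme $S$ to schemes of finite type over it, and also resolves their morphisms to $S$. Its hypothesis is supplied by Cossart and Piltant \cite{CP} when $\dim S\le3$.

\subsubsection{General quasi-excellent schemes}
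One expects every qe scheme to have a regular alteration. In characteristic zero there is even a resolution \cite{T08}. In other characteristics, Gabber's local uniformization theorem \cite{ILO} gives regular schemes locally in the alteration topology, but not a proper morphism. The proof in \cite{T08} improves one point at a time while leaving the regular locus alone. De Jong's alterations do not allow this, because they blow up regular points without control.

\subsubsection{Refinements for varieties}
Over a perfect field, Bhatt and Snowden \cite{BS} make the alteration finite \'etale near finitely many prescribed smooth points. Perry and Schreieder \cite{PS} recently sketched a resolution of varieties when the characteristic is large relative to the dimension. Neither result concerns general qe schemes.

\subsection{Main results}

\subsubsection{Absolute desingularization}
A pair $(X,Z)$ is {\em regular} if $X$ is regular and $Z$ is the support of an snc divisor. The regular locus of a qe pair is open.

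\begin{theor}\label{mainth}
Let $X$ be an integral separated qe $\Fp$-scheme of finite Krull dimension, and let $Z\subsetneq X$ be a closed subset.

(i) There is a separable projective $p$-alteration $b\colon X'\to X$ such that $X'$ is regular and $b^{-1}(Z)$ is an snc divisor.

(ii) If $X$ has an ample line bundle, then $b$ can be chosen finite and flat over the whole regular locus of $(X,Z)$.
\end{theor}

No base scheme appears here. The theorem applies in every dimension to all $F$-finite noetherian domains, which are excellent and finite-dimensional by \cite{Kunz}. It also applies to affinoid domains and to arbitrary localizations of complete local domains of characteristic $p$. It adds to \cite[Theorem~1.2.5]{T17} even for varieties: separability is obtained there over perfect fields only, and (ii) has no counterpart.

\subsubsection{Desingularization of morphisms}
The main theorem of \cite{T17} now becomes unconditional over such schemes. Recall that a morphism is {\em pseudo-projective} if it is a local isomorphism followed by a projective morphism.

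\begin{theor}\label{relth}
Let $S$ be a separated qe $\Fp$-scheme of finite dimension. Let $f\colon X\to S$ be a morphism of finite type taking generic points to generic points, and let $Z\subset X$ be closed and nowhere dense. Then $X$ is universally $p$-resolvable. Moreover, there are projective $p$-alterations $S'\to S$ and $b\colon X'\to X$ with regular sources, a pseudo-projective morphism $f'\colon X'\to S'$ over $f$, and an snc divisor $\Delta'\subset S'$, such that $Z'=b^{-1}(Z)\cup f'^{-1}(\Delta')$ is snc and $(X',Z')\to(S',\Delta')$ is log smooth.
\end{theor}

\begin{rem}
The statement one ultimately wants covers all qe schemes, and we do not prove it in mixed characteristic. Our argument detects regularity by derivations that integrate to automorphisms, and no automorphism moves $p$. Separatedness and finiteness of the dimension are used only for the Bertini arguments of Section~\ref{multisec}. As in \cite{T17}, the alteration is not claimed to be Galois.
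\end{rem}

\subsection{The method}

\subsubsection{Localization}
We follow the noetherian induction of \cite{T08}. At each step the singularities lie in the closed fiber of a scheme projective over a complete local ring. We remove them by a stack with finite, possibly non-reduced, stabilizers, without changing anything outside that fiber. Such a modification descends from the completion.

\subsubsection{Equivariant principalization}
Sections \ref{modelsec} and \ref{curvesec} principalize ideals containing a power of $h$ on $(\bP^1_{k[[h]]})^n$, equivariantly for a group that need not act $k$-linearly. We project along one line at a time, as in \cite{dJ} and \cite{BP}. The inductive step is a stable modification theorem for stacky lines. Its proof is modeled on \cite{T10}, from which we take the use of uniqueness and of Riemann--Zariski spaces. The local input is the uniformization of Abhyankar valuations, by the method of \cite{KK}.

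\subsubsection{Tubes}
In Section~\ref{tubesec} we embed a torus torsor over the given formal scheme into $(\bP^1)^N$. We then replace it by a tube, in the spirit of the tubular neighborhoods of \cite{AS}. The tube is invariant under small translations of the coordinates and of the coefficient field. These translations lift to a principalization, where they move the strict transform in all its normal directions. This forces the strict transform to be regular.

\subsubsection{Multisections}
Section~\ref{multisec} passes from stacks to schemes. Kresch and Vistoli \cite{KV} do this by complete intersections that avoid all stacky points, but the resulting degree is divisible by the orders of the stabilizers. To get a power of $p$ we avoid only the wild points. We treat the tame ones with a multigraded Hilbert scheme \cite{HS} over the stack of abelian covers \cite{To}. This is an algebraic relative of the Fukaya--Ono perturbations used in \cite{AB}.

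\subsection{Conventions}\label{convsec}
All schemes are over $\Fp$, and qe schemes are noetherian. We write $k_0$ for the union of the finite fields of $p$-power degree over $\Fp$. It is an infinite field.

Our stacks are quotients $[W/B]$, where $B$ is a product of general linear groups acting properly. We use the following standard facts, see \cite{KM,EHKV}. The map to the coarse space is a proper universal homeomorphism and commutes with flat base change. A power of any line bundle descends to the coarse space. \'Etale-locally on the coarse space, the stack has a finite flat cover by an affine scheme. Globally it has a finite cover by a scheme, on which ampleness can be tested. For noetherian stacks, properness can be checked on valuation rings whose generic point lies in a given dense open set: one applies this criterion to $B\times W\to W\times W$ and then to the coarse space.

\section{Equivariant models}\label{modelsec}

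\subsection{Models}

\subsubsection{The tower}\label{towersec}
Fix a field $k\supseteq k_0$. Put $R=k[[h]]$ and $S_n=(\bP^1_R)^n$, with coordinates $z_1,\dots,z_n$. The {\em boundary} of $S_n$ is the union of the divisors $h=0$ and $z_i=\infty$. The {\em generic part} $Y^\circ$ of an $R$-scheme $Y$ is the locus $h\ne0$. An ideal is {\em open} if it contains a power of $h$.

Let $G$ be a smooth connected $k_0$-group in which $G(k_0)$ is dense. Fix compatible actions of $G$ on the $k_0$-schemes $\Spec R/h^j$. A projective $R$-scheme, or a coherent sheaf on one, is {\em equivariant} if these actions are lifted compatibly to its reductions modulo all $h^j$. By Grothendieck's existence theorem, $G(k_0)$ then acts on the scheme or sheaf itself. An open ideal stable under $G(k_0)$ is stable under $G$, so its blow-up is equivariant. The Lie algebra of $G$ acts by derivations on the completed local rings at points of $h=0$.

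We assume that $S_0,\dots,S_N$ are equivariant, compatibly with the projections $S_{n+1}\to S_n$, and that $G$ preserves each divisor $z_i=\infty$.

\subsubsection{Definition of models}
Let $S=S_n$. A finite, possibly empty, list of equivariant vector bundles $F_i$ of ranks $r_i$ on $S$ determines the group $B=\prod\mathrm{GL}_{r_i}$ and the frame bundle with its compactification:
$$\Fr=\prod\mathrm{Isom}(\cO^{r_i},F_i)\ \subset\ P=\prod\bP\bigl(\mathrm{Hom}(\cO^{r_i},F_i)\oplus\cO\bigr).$$
Here {\em invariant} will mean stable under both $B$ and $G(k_0)$. A {\em model} of $S$ consists of such a list, the blow-up $\widetilde P$ of an invariant open ideal on $P$, and an invariant open subscheme $W\subseteq\widetilde P$, such that:
\begin{itemize}
\item[(M1)] $W^\circ=\Fr^\circ$;
\item[(M2)] $\cS=[W/B]$ is proper over $S$;
\item[(M3)] some invariant Cartier divisor on $W$ supported on $h=0$ descends to an $S$-ample divisor on the coarse space of $\cS$.
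\end{itemize}
Thus $\cS^\circ=S^\circ$. A model $\cS'$ {\em dominates} $\cS$ if its list contains that of $\cS$ and the projection $W'^\circ\to W^\circ$ extends to $W'\to W$. A model of $S_n$ pulls back to a model of $S_{n+1}$.

\begin{lem}\label{modellem}
(i) The blow-up of a model along an invariant open ideal is a model. So is its normalization.

(ii) If two models dominate a third, then the closure of the generic part in their fiber product is a model.
\end{lem}
\begin{proof}
(i) Extend the ideal, by schematic closure, to an ideal $\gb$ on $\widetilde P=\mathrm{Bl}_\ga P$. For large $j$ the ideal $\ga^j\gb$ is generated by its direct image, which is an invariant open ideal on $P$. So the composite is a blow-up of the required kind. For (M3), combine the given divisor with the exceptional one. The normalization $W^\nu$ is the blow-up of $h^j\cO_{W^\nu}\subseteq\cO_W$ for large $j$.

(ii) Use the union of the lists, the product of the two ideals, and the sum of the two divisors.
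\end{proof}

\subsection{Norms}

\subsubsection{Test points}
A {\em test ring} is a valuation ring $V$ whose fraction field $K$ is algebraically closed and spherically complete. Its height is arbitrary, and its residue field is denoted by $\kappa$. Every valuation ring extends to a test ring. Localizations of test rings, and their quotients by prime ideals, are test rings. A {\em test point} of an $R$-scheme is a point with values in a test ring in which $h\ne0$.

A {\em norm} on an equivariant vector bundle $F$ on $S$ assigns to each test point $b$ a free $V$-lattice $\Lambda_b\subset b^*F\otimes K$, subject to two conditions:
\begin{itemize}
\item[(N1)] The lattices are compatible with extensions of $V$ and with $G(k_0)$.
\item[(N2)] There are an affine scheme $T$ of finite type over $S$ and a basis of $F$ over $T^\circ$ with the following properties. Every test point lifts to $T$ after an extension, and at every test point of $T$ the basis generates the lattice.
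\end{itemize}
We write $\|\ \|_b$ for the norm with unit ball $\Lambda_b$. By (N2), the lattices are compatible with localizations and quotients of $V$. They also lie between $h^jb^*F$ and $h^{-j}b^*F$ for a fixed $j$.

\begin{prop}\label{normprop}
Let $F$ carry a norm with $\Lambda_b\subseteq b^*F$ for all $b$. Then there is a model $[W/\mathrm{GL}_r]$, with list $F$, such that the $V$-points of $W$ over any test point $b$ are exactly the bases of $\Lambda_b$.
\end{prop}
\begin{proof}
Say that forms $f_i$ of degree $e$ on $F$ {\em compute the norm} at $b$ if $\|v\|_b^e=\max|f_i(v)|$ for all $v$. Equivalently, in a basis of $\Lambda_b$ they have coefficients in $V$, and their reductions have no common zero in $\bP^{r-1}_\kappa$.

Step 1. {\it Forms at one point.} Let $b$ be a test point with $\bigcap h^jV=0$. Let $s\in S^\circ$ be the image of its generic point, and put $V_0=V\cap k(s)$. This valuation ring has finite height, since it is centered on a noetherian scheme with function field $k(s)$. By (N2), the closure of the generic fiber of $T_{V_0}$ is faithfully flat over $V_0$, so it has a quasi-finite faithfully flat multisection. Hence there is a finite normal extension $K_1/k(s)$ such that one, and therefore every, extension of $V_0$ to $K_1$ lifts to $T$.

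The resulting lattices glue to a free module over the integral closure of $V_0$ in $K_1$, whose spectrum is finite. This module is stable under $\mathrm{Aut}(K_1/k(s))$. Let $\ell_1,\dots,\ell_r$ be a basis of its dual, and let $c_{ij}$ be the $j$th coefficient of the characteristic polynomial of $\ell_i$ over $k(s)$. Then
$$\max_{i,j}|c_{ij}(v)|^{1/j}=\max_{i,\sigma}|(\sigma\ell_i)(v)|=\|v\|.$$
So suitable powers $f_i$ of these coefficients compute the norm at all test points that extend a localization of $V_0$.

Lift the $f_i$ to $\cO_{S,s}$, and let $O\subset\cO_{S,s}$ be the preimage of $V_0$. We claim that the $f_i$ compute the norm at every test point $\Spec V'\to\Spec O$. If $h$ is a unit in $V'$, this holds because they have no common zero over $O[1/h]=\cO_{S,s}$. Otherwise the condition can be checked over $V'/\bigcap h^jV'$, which extends a localization of $V_0$.

Step 2. {\it Global forms.} The ring $O$ is the union of the local rings at the centers of $b$ on the blow-ups of open ideals. Indeed, to obtain $u/u'\in O$ with $u'(s)\neq0$, blow up $(u,u',h^j)$ for large $j$. Now consider the space of valuations of $\cO(T)$ that are bounded by $1$ and do not vanish on $h$. It is compact in the constructible topology, and computing the norm is a constructible condition on it. By Step 1, the $f_i$ therefore compute the norm on a neighborhood of the center of $b$ in some such blow-up.

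Any test point at which $h$ is not a unit has the same centers as its quotient by $\bigcap h^jV$. By compactness again, there is a normal blow-up $S'\to S$ of an open ideal, covered by finitely many open sets on which forms of one degree $e$ compute the norm. Consider the sheaf on $S'$ of forms $f$ with poles on $h=0$ such that $|f(v)|\le\|v\|^e$ at all test points. Locally it consists of the forms integral over the $f_i$, so it is coherent. After a twist it is generated by its direct image on $S$. We obtain an open ideal $\ga$ and a coherent subsheaf $I\subseteq\Sym^eF^\vee$ on $S$ with
$$\|v\|_b^e=|I(v)|/|\ga|_b\quad\text{for all $b$ and $v$.}$$
By (N1) this identity holds for every translate $(gI,g\ga)$, and hence for the sums of the translates. So we may assume that $I$ and $\ga$ are invariant.

Step 3. {\it The model.} Let $v_1,\dots,v_r$ be the universal vectors on $\mathrm{Hom}(\cO^r,F)$. Let $\gb$ be generated by $\ga$ and the coefficients of the forms $f(\sum x_iv_i)$, $f\in I$. In the blow-up of $\ga\gb$, let $W_0$ be the open set where $\ga$ generates $\gb$. It is affine over $\mathrm{Bl}_\ga S$. Let $W\subseteq W_0$ be the open set where these forms, divided by a generator of $\ga$, have no common zero in $\bP^{r-1}$. The test points of $W$ are the bases of the lattices. This gives (M1), and also (M2), because the bases of a lattice form a single $\mathrm{GL}_r(V)$-orbit.

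Over an affine open subset of $\mathrm{Bl}_\ga S$, the scheme $W$ is covered by the non-vanishing loci of resultants of $r$ of our forms. These are semi-invariants whose weight is a positive power of the determinant. Each locus is affine, so it has an affine coarse space by geometric reductivity \cite{Se}. Hence a multiple of the divisor of $v_1\wedge\dots\wedge v_r$ descends to a divisor that is ample over $\mathrm{Bl}_\ga S$. This gives (M3).
\end{proof}

\section{Stable modification of stacky lines}\label{curvesec}

Fix a model $\cS=[W/B]$ of $S_{n+1}=\bP^1_S$, where $S=S_n$. Let $S'$ be its coarse space and put $m=\dim B$. Until \S\ref{famsec} we also fix a test point $\Spec V\to S$. We may assume $V\ne K$.

\subsection{Good trees}

\subsubsection{Trees}
A {\em tree} is a semistable $V$-model $C$ of $\bP^1_K$, with $\infty$ in its smooth locus, such that $\bP^1_K\to S'$ extends to $C$. Trees exist, since one can separate the roots of polynomials defining the map to $S'$. The components of $C_\kappa$ correspond to finitely many closed discs in $K$, the {\em vertices}. The closed points of $C_\kappa$ correspond to the complementary open discs and annuli, and each local ring depends only on the disc or annulus.

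Let $W_C$ be the normalization of the closure of $\Fr_K$ in $W\times_{S'}C$, and let $H\subset W_C$ be the closure of the fiber over $\infty$. We use the reduced fiber theorem \cite[Theorem~$2.1'$]{BLR} in the following form. If a flat $V$-scheme of finite type has smooth generic fiber, then its normalization is finite over it, finitely presented, and has reduced fibers. Conversely, a flat $V$-scheme of finite type with smooth generic fiber and reduced fibers is normal. In particular, $W_C$ commutes with extensions of $V$.

The map $[W_C/B]\to C$ is proper, quasi-finite and birational, so $C$ is the coarse space. Thus each geometric fiber of $W_C\to C$ is one $B$-orbit, of dimension $m$. Every orbit specializes to an orbit in the closed fiber $W_{C,\kappa}$.

\subsubsection{Goodness}
A smooth point of $C_\kappa$ is {\em good} if $W_{C,\kappa}$ and $H_\kappa$ are smooth over it. A node is {\em good} if, over it, $W_{C,\kappa}$ is the union of two smooth components with reduced intersection. Both conditions can be checked at the generic point of the orbit. We apply the same word to the corresponding discs and annuli. A tree is {\em good} if all closed points of $C_\kappa$ are good. Since $W_{C,\kappa}$ is reduced, all but finitely many residue discs of any closed disc are good.

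\begin{lem}\label{cutlem}
(i) Every $a\in\bP^1(K)$ has a neighborhood in which all open discs are good.

(ii) Let $a\in K$, and let $|K^\times|=\Gamma_-\sqcup\Gamma_+$ with $\Gamma_-<\Gamma_+$ and both parts non-empty. Then the annulus $r_1<|z-a|<r_2$ is good for all sufficiently large $r_1\in\Gamma_-$ and sufficiently small $r_2\in\Gamma_+$.
\end{lem}
\begin{proof}
(i) Since $\cS$ is proper and $K$ is algebraically closed, there is a point of $W(V)$ over $a$. Extend its generic point to a rational section of $\Fr_K$. The coordinates of an affine chart of $W$ become rational functions that are integral at $a$, and hence on a small disc around $a$. So on open discs inside it we have a section $C\to W$. There the map $B\times C\to W\times_{S'}C$ is finite and birational, whence $W_C=B\times C$.

(ii) Assume $a=0$. The cut defines a valuation $\xi$ of $K(z)$ with $\Gamma_-<|z|<\Gamma_+$ and residue field $\kappa$. Choose an extension $O'$ of its valuation ring and a point of $W(O')$ over it. Restrict the Gauss valuation of $B_{O'}$ to $L=K(\Fr_K)$ along the orbit map. This gives an extension $w$ of $\xi$ centered at the generic point of an orbit in $W_\kappa$.

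The residue field of $w$ has transcendence degree at least $m$ over $\kappa$, and $\mathrm{trdeg}(L/K)=m+1$. So equality holds in Abhyankar's inequality. Hence the residue field is finitely generated over $\kappa$, and $|L^\times|/|K^\times|\cong\mathbf Z$. Choose $x\in L$ whose value generates this quotient, with $|x|^e=|cz|$ for some $e>0$ and $c\in K$. Let $t=(t_1,\dots,t_m)$ lift a separating transcendence basis of the residue field.

The generalized stability theorem \cite[Theorem~1.1]{Ku} says that a valued function field without transcendence defect over a defectless field is defectless. So $L/K(x,t)$ is unramified at $w$. By \cite[\S2.3]{T17}, $\cO_w$ is then essentially \'etale over the valuation ring of $K(x,t)$. That ring is the filtered union of the rings
$$O_{\alpha\beta}=V[t,x/\beta,\alpha/x]_{(\mathfrak m_V,\,x/\beta,\,\alpha/x)},\qquad \alpha,\beta\in K^\times,\quad|\alpha|<|x|<|\beta|.$$
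Therefore $\cO_w$ is a filtered union of local rings $O'_{\alpha\beta}$ essentially \'etale over $O_{\alpha\beta}$.

Once $|\alpha|$ and $|\beta|$ are close enough to the cut, $O'_{\alpha\beta}$ dominates a local ring of $W_V$, and $cz/x^e$ is a unit in it. It then dominates the local ring of the node that corresponds to $r_1=|\alpha^e/c|$ and $r_2=|\beta^e/c|$. Being normal, it dominates the local ring of $W_C$ at the generic point of the orbit over that node. This extension is birational, and it is quasi-finite because the coordinates of the node are $(x/\beta)^e$ and $(\alpha/x)^e$ up to units. By Zariski's main theorem the two rings are equal, so the node is good.
\end{proof}

\begin{prop}\label{existprop}
Every tree is dominated by a good tree.
\end{prop}
\begin{proof}
Call an open disc {\em resolvable} if finitely many vertices, including the vertices of the given tree that lie in it, divide it into good discs and annuli. By Lemma~\ref{cutlem}(i) at $\infty$, it suffices to show that every open disc in $K$ is resolvable.

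Suppose not, and take a maximal chain of non-resolvable open discs. By spherical completeness they have a common point $a$. Let $\Gamma_-$ be the set of values smaller than all their radii, and let $\Gamma_+$ be its complement. By Lemma~\ref{cutlem}(i), $\Gamma_-$ is non-empty. By Lemma~\ref{cutlem}(ii), there are a member $|z-a|<r_2$ of the chain and $r_1\in\Gamma_-$ such that the annulus $r_1<|z-a|<r_2$ is good and contains none of the given vertices. Almost all residue discs of $|z-a|\le r_1$ are good, so one of the others is not resolvable. It lies strictly inside every member of the chain, contradicting maximality.
\end{proof}

\subsection{Stable trees}

\subsubsection{Degrees}
Let $C$ be good. The nodes and the reduction of $\infty$ are its {\em special points}. The {\em degree} of a component of $C_\kappa$ is the degree of $\omega_{W_C/V}(H)$ on the corresponding component of $[W_{C,\kappa}/B]$. Only its sign matters.

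Suppose that the component is contracted in $S'_V$ or in a smaller tree. The corresponding component of $W_{C,\kappa}$ then maps onto an orbit, with generic point $w$. Its fiber over $w$ is a regular proper integral curve $E$. Each special point gives a closed point $e\in E$, and we put $[e]=[k(e):k(w)]$. By adjunction, the degree has the sign of
\begin{equation}\label{degeq}
d_E=-2\chi(\cO_E)+\sum_{e\in E\ \mathrm{special}}[e],
\end{equation}
where dimensions are taken over $k(w)$. If $g=h^0(\cO_E)$, then all $[e]$ and $\chi(\cO_E)$ are multiples of $g$, and $\chi(\cO_E)\le g$. Thus $d_E\ge(\nu-2)g$, where $\nu$ is the number of special points.

Call a component {\em redundant} if it is contracted in $S'_V$ and either $\nu=1$ and its degree is negative, or $\nu=2$ and its degree is zero. In both cases $\chi(\cO_E)=g$ and every $[e]$ equals $g$. A good tree without redundant components is {\em stable}. By the inequality above, a good tree is stable if and only if
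\begin{equation}\label{poleq}
\cN=\omega_{W_C/V}(H)^{l}\otimes\omega_{C/V}(\infty)^{-1}
\end{equation}
is ample relative to $W_V$ for all large $l$.

\begin{lem}\label{chilem}
Let $C\to\overline C$ be a map of trees with $C$ good, and suppose that it contracts some components to a point $c$. Let $w$ be the generic point of the orbit over $c$. Let $\delta$ be the colength of $\cO_{W_{\overline C,\kappa},w}$ in its normalization. Then
$$\delta=\sum_{\text{nodes }e\text{ over }c}[e]-\sum_{E\text{ over }c}\chi(\cO_E).$$
If $c$ is the reduction of $\infty$, then the length of $H_\kappa$ at $w$ is $[\infty]$.
\end{lem}
\begin{proof}
Let $M$ be the stalk at $w$ of the cone of $\cO\to R\pi_*\cO$, where $\pi\colon W_C\to W_{\overline C}$. Its cohomology modules are finitely presented and $V$-torsion, and their supports meet the closed fiber only in $w$. Lift a transcendence basis $t$ of $k(w)/\kappa$. After henselization, these modules are finitely presented torsion modules over the henselized Gauss valuation ring $V'$ of $K(t)$. So they are direct sums of modules $V'/(a)$ with $a\ne0$. Hence $M\otimes^L_V\kappa$ has Euler characteristic zero.

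By flatness, $M\otimes^L_V\kappa$ is the corresponding cone for the closed fibers. The components of $W_{C,\kappa}$ that are not contracted form the normalization at $w$. So the normalization sequence of $W_{C,\kappa}$ computes the same Euler characteristic as $\delta+\sum\chi(\cO_E)-\sum[e]$. The last claim follows by applying the same argument to $H$.
\end{proof}

\begin{prop}\label{uniqueprop}
There is exactly one stable tree.
\end{prop}
\begin{proof}
Step 1. {\it Contracting a redundant component gives a good tree.} Suppose that it carries one node. Then $\delta=0$ by Lemma~\ref{chilem}, so the closed fiber is smooth at $w$ and $g=1$. If the component also carries $\infty$, then $H_\kappa$ has length one at $w$ and so is smooth. Suppose that it carries two nodes. Then $\delta=g$. The normalization has two points of degree $g$ over $w$, so $\delta\ge2g-1$. Hence $g=\delta=1$, and the new node is good.

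Step 2. {\it A map $C\to\overline C$ of distinct good trees contracts a redundant component.} Choose $c$ as in Lemma~\ref{chilem}. The branches at $w$ are smooth, and so is $H$. Thus $[e]=1$ for $\infty$ and for the nodes that attach these branches. Summing \eqref{degeq} and using the lemma, we get $\sum d_E=-1$ if $c$ is not special, and $\sum d_E=0$ if $c$ is special. A component with $d_E<0$ is redundant. If there is none, then $c$ is special and all $d_E$ vanish. Some component over $c$ then has $\nu\ge2$, and it is redundant.

Step 3. Suppose that two components are redundant and we contract one. The other either keeps its special points or loses one of them, so it stays redundant. Therefore all maximal sequences of such contractions, starting from a given good tree, end at the same stable tree. By Proposition~\ref{existprop}, stable trees exist and any two are dominated by one good tree. By Steps 1 and 2, both are obtained from it by such sequences.
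\end{proof}

\subsection{Families}\label{famsec}

\begin{lem}\label{nodelem}
Let $C$ be good, and let $y\in W_{C,\kappa}$ lie over a node $Z_1Z_2=a$ of $C$. Let $t$ be a map from a neighborhood of $y$ to $\bA^m_V$ that is \'etale on the orbit of $y$. Then $t$ is \'etale-locally a curve $XY=f$, where $f$ has the same zero set as $a$. Consequently, a good (resp.\ stable) tree remains good (resp.\ stable) over every localization of $V$.
\end{lem}
\begin{proof}
The map $t$ is flat with a nodal fiber at $y$, which gives the equation over the strictly henselian base. Over the locus $f=0$, the function $Z_1$ cuts a relative Cartier divisor through $y$ on one of the two branches. So $a=Z_1Z_2$ vanishes on this locus. Conversely, let $a\in\gp$ for a prime $\gp\subset V$. The fiber of $W_C$ over $\gp$ is singular along the orbit over the node. This orbit has dimension $m$ and its closure contains $y$, so $f$ vanishes over $\gp$.

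It follows that all fibers are good near the closed fiber, and hence everywhere. The ampleness of \eqref{poleq} is preserved by localization.
\end{proof}

\begin{theor}\label{stableth}
There are a model $\cB=[W'/B']$ of $S$ and a model $[W''/B\times B']$ of $\bP^1_S$, dominating $\cS$ and $\cB$, with the following properties. Both $W''$ and the closure in $W''$ of the divisor $z_{n+1}=\infty$ of $W''^\circ$ are flat over $W'$. Their pullbacks to any test point of $W'$ are $W_C$ and $H$, where $C$ is the stable tree.
\end{theor}
\begin{proof}
Step 1. {\it Spreading out.} Take a test point over the generic point of $S$, with stable tree $C$. By Lemma~\ref{nodelem} all its fibers are good and stable. By uniqueness, $C=\bP^1$ and $W_C=\Fr$ over $V[1/h]$. The conditions on fibers are constructible. So $C$, $W_C$, $H$, the action of $B$, and the finite map to $W\times_{S'}C$ descend, with all these properties, to flat families over an integral affine scheme $T$ of finite type over $S$. At any test point of $T$ these families give the stable tree, by normality and uniqueness.

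The Riemann--Zariski space of $S$ is quasi-compact, and the image of that of $T$ is open in it \cite[\S3.1]{T17}. So we can replace $T$ by a finite disjoint union of such schemes, to which every valuation of $k(S)$ centered on $S$ lifts after an extension. Every test point is, up to extension, a quotient of such a valuation. Hence every test point lifts as well.

Step 2. {\it A norm.} Write $W_{C,T}$ for the family over $T$. Fix $l$ such that $\cN$ is ample on it relative to $W\times_ST$, and fix $j$ such that $\cN^j$ is relatively very ample. Let $\cL$ be an $S$-ample line bundle on $\widetilde P$, equivariant for $B$ and $G$, which agrees on the generic part with such a bundle $\cL_P$ on $P$. An invariant volume form on $B$ identifies $\cN^j\otimes\cL^{j'}$ on the generic part with the restriction of
$$\cM=\omega_{\bP^1_S/S}(\infty)^{j(l-1)}\otimes\cL_P^{j'}.$$
Extend the direct image of $\cN^j$ coherently to $\widetilde P_T$, compatibly with this identification on $P_T^\circ$, and take $j'$ large. Then $W_{C,T}$ is embedded, relative to $W\times_ST$, by sections of $\cN^j\otimes\cL^{j'}$ that extend to sections of $\cM$ on $P_T^\circ$. Moreover, the direct image $F$ of $\cM$ on $S$ is an equivariant vector bundle that commutes with base change.

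For a test point $b$ with stable tree $C$, let $\Lambda_b\subset b^*F\otimes K$ consist of the sections that are regular on $W_C$ as sections of $\cN^j\otimes\cL^{j'}$. This is the unit ball for the maximum of the absolute values at the generic points of $W_{C,\kappa}$. That norm takes values in $|K|$, so it has an orthonormal basis by spherical completeness. Any basis of $\Lambda_b$ embeds $W_C$ into $W_V\times\bP^{r-1}$, where $r$ is the rank of $F$.

Condition (N1) follows from Proposition~\ref{uniqueprop}. For (N2), note that a basis of $\Lambda_b$ is a basis of $F$ over $V[1/h]$ whose members are linearly independent on every fiber of $W_C$. Conversely, regular sections with these two properties form a basis of $\Lambda_b$. So we repeat Step 1 with such a basis added to the data.

Step 3. {\it Descent.} Multiply the lattices by a fixed power of $h$, and let $[W'/B']$ be given by Proposition~\ref{normprop}. Its universal frame defines a rational map $W'\times_S\widetilde P\dashrightarrow\bP^{r-1}$ that is regular on the generic part. The closure $\Gamma$ of its graph is projective over $W'$ and flat over $W'^\circ$.

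Take the direct image on $W'$ of a high power of $\cL\otimes\cO(1)$ on $\Gamma$. Its first non-zero Fitting ideal is invariant and open. Blowing it up resolves the map to the Hilbert scheme, and so makes the strict transform of $\Gamma$ flat. Flatten the closure of $\infty$ in the same way. Let $W''$ be the part of the flattened $\Gamma$ over $W$. It is obtained from the closure of the generic part of $W'\times_SW$ by blowing up the base ideal of the frame, so it defines a model by Lemma~\ref{modellem}. By flatness, its pullback to a test point is the closure of $\Fr_K$ in $W_V\times\bP^{r-1}$, which is $W_C$. The same applies to $H$.
\end{proof}

\subsection{Resolution of models}

\begin{theor}\label{towerth}
Every model of $S_n$ is dominated by a model $[W/B]$ such that $W$ is regular and the preimage of the boundary of $S_n$ is snc.
\end{theor}
\begin{proof}
For $n=0$, normalize. The closed fiber of the stack is zero-dimensional, so every invariant closed subset of $h=0$ is a union of irreducible components. Hence $W$ and its reduced closed fiber are regular.

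For the inductive step apply Theorem~\ref{stableth}. By induction and Lemma~\ref{modellem}(ii), we may assume that $W'$ is regular with snc boundary. The closure of $\infty$ is smooth over $W'$ and lies in the smooth locus of $W''\to W'$. At a non-smooth point, $W''$ is \'etale-locally a curve $XY=f$ over $W'\times\bA^m$.

The function $f$ has no zero on the generic part. Otherwise there would be a test point along which $f$ vanishes identically, contradicting Lemma~\ref{nodelem}. So $f$ is a unit times a monomial $\prod t_i^{n_i}$ in equations of the components of $h=0$ on $W'$.

We resolve these singularities by the computation of \cite[3.2--3.5, 4.25--4.28]{dJ}, blowing up one irreducible component of the singular locus at a time. The centers $X=Y=t_i=0$ with $n_i\ge2$ come first, and each lowers $n_i$ by two. When all $n_i\le1$, we use the centers $X=Y=t_i=t_j=0$. The result is regular, its boundary has normal crossings, and the boundary components not contained in $h=0$ are regular. Blowing up the strata of $h=0$ in order of increasing dimension makes the boundary snc. All centers lie in $h=0$, and they are invariant because $B$ and $G$ are connected.
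\end{proof}

\section{Tubes}\label{tubesec}

\subsection{The setting}

\subsubsection{Data}\label{datasec}
Let $X$ be an integral qe scheme, and let $x\in X$ be a non-generic point with closure $\bar x$. Let $Y\to X$ be a normal projective alteration and $Z\subsetneq Y$ a closed subset containing the preimage of $\bar x$. Assume that $(Y,Z)$ is regular over $X\setminus\bar x$.

After blowing up over $\bar x$ and normalizing, we may assume that there are effective Cartier divisors $Z_0,\dots,Z_l$ as follows. The support of $Z_0$ is the preimage of $\bar x$, and outside $Z_0$ the divisors $Z_1,\dots,Z_l$ are the reduced components of $Z$.

Choose a coefficient field of $\widehat\cO_{X,x}$ and a compositum $k=k(x)k_0$. Put $A=\widehat\cO_{X,x}\widehat\otimes_{k(x)}k$. The map $\cO_{X,x}\to A$ is regular, so $Y_A$ is normal and the pair is regular outside the closed fiber.

\subsubsection{The embedding}
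Choose an $X$-ample line bundle $L$ on $Y$ such that each of $L,L(Z_0),\dots,L(Z_l)$ has sections on $Y_A$ embedding the projective $k$-scheme $Z_{0,A}$. Let $\widetilde Y\to Y_A$ be the torsor under $\bT=\mathbf G_m^{l+2}$ that trivializes $L$ and all $\cO(Z_j)$. On $\widetilde Y$ the chosen sections become functions $x_i$, and $Z_0,Z_1,\dots,Z_l$ acquire equations $h,s_1,\dots,s_l$.

Let $S_N$ be the product of projective lines over $R=k[[h]]$ with coordinates $1/s_j$ and $x_i$. In its formal completion, let $\Omega$ be the open set where all $s_j$ and $x_i$ are finite and none of the $l+2$ groups of coordinates $x_i$ vanishes simultaneously. The completion of $\widetilde Y$ along $h=0$ is a closed formal subscheme of $\Omega$, since this is true modulo $h$. Its ideal $I$ is $\bT$-invariant. It is normal, so its codimension $c$ is locally constant. The ideals below are defined near each connected component separately.

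\subsubsection{Derivations}
Choose a $p$-basis $\{\beta\}$ of $k$. Let $\partial_1,\dots,\partial_u$ be a list consisting of all $\partial/\partial x_i$ and finitely many $\partial/\partial\beta$. Let $\gd$ be the ideal of $c\times c$ minors of the matrix with rows $(\partial_1F,\dots,\partial_uF)$, $F\in I$.

\begin{lem}\label{jaclem}
For a suitable list, $h^a\in I+\gd$ for some $a$.
\end{lem}
\begin{proof}
By noetherianity, we can choose the list so that enlarging it does not change $I+\gd$. Let $O$ be the completed local ring of $\Omega$ at a closed point, and let $\gp\supseteq I$ be a prime of $O$ with $h\notin\gp$. It suffices to show that $\gd\not\subseteq\gp$.

At $\gp$, the ideal $I$ is generated by $c$ elements which, together with the $s_j\in\gp$, are part of a regular system of parameters. We use Nagata's Jacobian criterion \cite[Theorem~30.10]{Ma}: for a prime $\gp$ of a power series ring over a field, the Jacobian matrix of $\gp$ with respect to all derivations has rank $\mathrm{ht}\,\gp$ at $\gp$. Every derivation of $O$ is a pointwise convergent combination of the partial derivatives in $\beta,x_i,s_j,h$, and ideals of $O$ are closed. So these partial derivatives suffice in the criterion. Hence $I$ has Jacobian rank $c$ at $\gp$ with respect to the $\beta$, the $x_i$, $h$, and the $s_j\notin\gp$.

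The Lie algebra of $\bT$ preserves $I$. So for $F\in I$, both $h\,\partial F/\partial h$ and $s_j\,\partial F/\partial s_j$ are congruent modulo $I$ to fixed combinations of the $\partial F/\partial x_i$. These columns can therefore be omitted.
\end{proof}

\subsection{The tube theorem}

\subsubsection{The group and the tube}
Fix $n>a$. The vector fields $v_i=h^n\partial_i$ integrate to an action of $\mathbf G_a^u$ in the sense of \S\ref{towersec}. It sends $x_i$ to $x_i+h^nt_i$ and each listed $\beta$ to $\beta+h^nt_\beta$. It fixes $h$, the $s_j$ and the other $\beta$. This determines the action on $k$, because $k$ is formally \'etale over the polynomial ring on a $p$-basis. The torus $\bT$ normalizes this action, and $G=\bT\ltimes\mathbf G_a^u$ satisfies the assumptions of \S\ref{towersec}.

Consider the matrix with rows $(F,\partial_1F,\dots,\partial_uF)$, $F\in I$. Let $\mathfrak g\subseteq I$ be generated by those $c\times c$ minors that involve the first column. The {\em tube ideal} is
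$$J=\mathfrak g+h^n\gd+(I,h^n)^2.$$
It is open and $\bT$-invariant. A translation is the identity modulo $h^n$, and it sends $F$ to $F+h^n\sum t_i\partial_iF$ modulo $h^{2n}$. So it preserves $(I,h^n)^2$. Modulo this ideal, it fixes $h^n\gd$ and changes each generator of $\mathfrak g$ by an element of $h^n\gd$. Thus $J$ is $G$-invariant.

Extend $J$ to $S_N$ by schematic closure, and apply Theorem~\ref{towerth} to its blow-up. We get a regular model $[W/B]$ with snc boundary on which $J$ is invertible. On the formal completion of $W$ over $\Omega$, let $I'$ be the saturation of $I$ with respect to $h$. It is the ideal of the strict transform.

\begin{theor}\label{tubeth}
The strict transform $V(I')$ is regular and transversal to all strata of the boundary of $W$.
\end{theor}
\begin{proof}
Let $O$ be the completed local ring of $W$ at a closed point of $V(I')$. The ideal $J$ is generated by elements of $I$, by $h^{2n}$, and by the elements $h^n\Delta$ with $\Delta$ a minor generating $\gd$. One of these generates $JO$. In $O/I'$ the element $h$ is neither a unit nor a zero divisor, and the image of $J$ contains $h^{n+a}$. Since $a<n$, the generator must have the form $h^n\Delta$. After renumbering, $\Delta=\det(\partial_iF_j)_{1\le i,j\le c}$.

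Let $g_j\in\mathfrak g$ be obtained from this determinant by replacing the column of $\partial_j$ with $(F_1,\dots,F_c)$. Then $\partial_ig_j\equiv\delta_{ij}\Delta$ modulo $I$ for $i,j\le c$. Put $f_j=g_j/(h^n\Delta)\in O$. Since $h^n\Delta$ divides $h^{2n}$, it is not a zero divisor modulo $I'$, and $f_j\in I'$.

By equivariance, the derivations $v_i=h^n\partial_i$ act on $O$. Applying $v_i$ to $g_j=h^n\Delta f_j$ gives
$$v_i(f_j)\equiv\delta_{ij}\pmod{I'}.$$
On the other hand, $v_i$ preserves the ideal of the reduced divisor $h=0$ and kills each $s_j$. So it preserves the ideal of every boundary component. Hence $f_1,\dots,f_c$ and the equations of the boundary components are linearly independent in $\mathfrak m_O/\mathfrak m_O^2$.

It remains to see that the prime $(f_1,\dots,f_c)\subseteq I'$, of height $c$, equals $I'$. The minimal primes of $I'$ do not contain $h$, and $I$ is locally generated by $c$ elements where $h\ne0$. So these primes have height at most $c$, and equality follows.
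\end{proof}

\subsection{Descent from the completion}

\begin{theor}\label{localth}
In the situation of \S\ref{datasec}, we can extend scalars to a finite subfield of $k_0$ and remove from $X$ a proper closed subset of $\bar x$ so that the following holds. There is a regular quotient stack $\cX$, proper over $Y$ and with coarse space projective over $Y$, such that $\cX\to Y$ is an isomorphism over $X\setminus\bar x$ and the preimage of $Z$ is snc.
\end{theor}
\begin{proof}
The diagonal $\mathbf G_m\subset\bT$ acts on $h,s_j,x_i$ with positive weights. By the graded Nakayama lemma, each bundle in the list of $[W/B]$ has a basis of $\bT$-eigenvectors on the formal affine space containing $\Omega$. So on the completion of $\widetilde Y$ it is the pullback of a direct sum of tensor monomials in $L$ and the $\cO(Z_j)$. These sums are defined on $Y$. Let $\Fr_Y\subset P_Y$ be their frame bundle and its compactification.

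The open ideal defining $\widetilde P$ is $\bT$-invariant. It therefore induces an ideal on $P_{Y,A}$ containing a power of the ideal of $Z_0$. Likewise, $W$ induces an open subset of the closed fiber of the blow-up of this ideal. Let $W_A$ be the union of this subset with $\Fr_{Y,A}^\circ$. It is open, because on $W$ the equation of $P\setminus\Fr$ divides a power of $h$. The pullback of its completion to $\widetilde Y$ is $V(I')$. By Theorem~\ref{tubeth}, $W_A$ is regular and the preimage of $Z$ is snc.

Take a complete discrete valuation ring that maps to $Y_A$ with $h\ne0$ and is centered on the closed fiber. It lifts to the completion of $\widetilde Y$, and the frames over it that are points of $W_A$ are those that are points of $W$. So $[W_A/B]$ is proper over $Y_A$. The divisor in (M3) induces a relatively ample divisor on its coarse space, as one checks on fibers.

The ideal and the open subset are given by finitely many equations on an infinitesimal neighborhood of the closed fiber. So they are defined over $k(x)k_1$ for a finite field $k_1\subset k_0$. This defines them over the local ring of one point of $X\otimes k_1$ above $x$, and we use the conjugate data at the other points. All the required properties descend from $A$ by faithful flatness. Finally, extend the ideal and the complement of the open subset over $\bar x$ by taking closures. Nothing changes over $X\setminus\bar x$. Properness and projectivity spread to a neighborhood of $x$, and so does regularity of the pair, by quasi-excellence.
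\end{proof}

\section{Desingularization by $p$-alterations}\label{multisec}

\subsection{General sections}

\subsubsection{Terminology}
In this section all schemes are qe of finite dimension. A constructible set has {\em dimension at most $d$} if it is a finite union of locally closed sets of Krull dimension at most $d$. A {\em general} tuple in $k_0^u$ is chosen one coordinate at a time, each outside a finite set that depends on the previous ones. Finitely many such conditions can be met simultaneously. A general tuple avoids any given hypersurface over any field.

After choosing a tuple, we tacitly extend scalars to the finite field it generates and pass to a connected component. For a normal scheme this is a finite \'etale $p$-alteration. Differentials are taken over $\Fp$.

\begin{lem}\label{bertinilem}
(i) Let $\Sigma\subseteq Y\times\bA^u$ be constructible, with fibers over $Y$ of codimension at least $c$. For general $a$, the set $\{y:(y,a)\in\Sigma\}$ has dimension at most $\dim Y-c$.

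(ii) Let $f_1,\dots,f_u$ be functions on a regular scheme $Y$. The set of $(y,a)$ such that $\sum a_idf_i$ vanishes at $y$ is constructible.

(iii) Let $A$ be an ample line bundle on a scheme, and let $(Y,Z)$ be a regular pair with $Y$ open in that scheme. For large $j$, a general member of any sufficiently large finite-dimensional space of sections of $A^j$ is transversal to $Y$ and to all strata of $Z$.
\end{lem}
\begin{proof}
(i) We have $\dim\Sigma\le\dim Y+u-c$. Fixing a general value of one coordinate avoids the generic points of all pieces of $\Sigma$, and so lowers this bound by one.

(ii) Along an irreducible closed subset, linear relations at the generic point spread out. So does linear independence: $df_1,\dots,df_j$ are independent at $y$ if and only if $\cO_y[T_1,\dots,T_j]/(T_i^p-f_i)$ is regular, which is an open condition. Now use noetherian induction.

(iii) Given an irreducible closed subset of a stratum, choose a regular point of it whose local ring has maximal dimension $r$, and regular parameters $f_1,\dots,f_r$ there. Their differentials are independent on a dense open subset $Y_1$, and $\dim Y_1=r$. By noetherian induction, finitely many such sets cover the stratum. After subdividing them, we may assume that our space contains $\sigma,\sigma f_1,\dots,\sigma f_r$ with $\sigma$ invertible on $Y_1$. The vanishing of a section and its differential at a point of $Y_1$ then imposes at least $r+1$ conditions. Apply (i) and (ii).
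\end{proof}

\subsection{Tame points}

\subsubsection{A Hilbert scheme}\label{hilbsec}
Let $\Xi$ be a finite abelian group of order prime to $p$, with dual group scheme $D$. Take variables $z_\lambda$ for $0\ne\lambda\in\Xi$, and put $z_0=1$. The monomials $z_\lambda z_{\lambda'}/z_{\lambda+\lambda'}$ generate the coordinate ring of an affine toric variety over $\Fp$. Let $\Theta$ be a projective toric resolution of it. It carries the $\Xi$-graded algebra $\cZ=\bigoplus\cO_\Theta z_\lambda$.

Let $A'=\bigoplus A'_\lambda$ be a $\Xi$-graded regular ring, finite over $A'_0$. Let $\widetilde Q\to\Spec A'_0\times\Theta$ be the scheme of graded algebra surjections $A'\to\cZ$. The torus that rescales the $z_\lambda$ acts freely on it. The quotient $Q$ is projective over the multigraded Hilbert scheme, a closed subscheme of $\prod\bP(A'_\lambda)$. So $Q\to\Spec A'_0$ is projective, and it is an isomorphism where $D$ acts freely. The group $D$ acts on $\widetilde Q$ through the torus, hence trivially on $Q$. An element $f\in A'_\lambda$ gives a function $\xi(f)$ on $\widetilde Q$ by the rule $f\mapsto\xi(f)z_\lambda$.

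\begin{lem}\label{hilblem}
The scheme $\widetilde Q$ is regular. Suppose that homogeneous elements $f_1,\dots,f_u$ have independent differentials over a point $x\in\Spec A'_0$. Then the $\xi(f_i)$, together with \'etale coordinates on $\Theta$, have independent differentials at every point of $\widetilde Q$ over $x$.
\end{lem}
\begin{proof}
It suffices to check the infinitesimal lifting property over $x$ for the map $\widetilde Q\to\Theta\times\bA^u$, with Artin local test rings. So we must lift a graded homomorphism $A'\to\cZ\otimes O/\mathfrak n$ to $\cZ\otimes O$, where $\mathfrak n^2=0$, with prescribed values on the $f_i$. An ungraded lift exists, because the local rings of $A'$ over $x$ are formally smooth over $\Fp[f_1,\dots,f_u]$ for their adic topologies. Since $\mathfrak n^2=0$, the degree-preserving part of this lift is again a ring homomorphism.
\end{proof}

\subsection{Multisections of $p$-power degree}

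\begin{theor}\label{multith}
Let $X$ have an ample line bundle. Let $\cX=[W/B]$ be a connected regular stack whose coarse space $Y$ is projective, but not finite, over $X$. Let $\Delta\subset\cX$ be an snc divisor. Assume that $\cX\to Y$ is an isomorphism over an open set $U$ containing the complement of $\Delta$. Then there is a separable projective $p$-alteration $Y'\to Y$, finite and flat over $U$, such that $Y'$ is regular and the preimage of $\Delta$ is snc.
\end{theor}
\begin{proof}
Put $d=\dim Y$ and $m=\dim B$.

Step 1. {\it The ambient stack.} Choose a vector bundle $\cE_0$ on $\cX$, of rank $a$, which has $\cO$ as a summand and on which the stabilizers act faithfully. Let $\cF\to\cX$ be its full flag bundle, of relative dimension $f$, with tautological line bundles $\ell_1,\dots,\ell_a$. Choose a $p$-power $q_0$ and an integer $e$ prime to $p$ such that all $\ell_i^{eq_0}$ descend to the coarse space. Put $\Xi=(\mathbf Z/e)^a$ and $L_\lambda=\bigotimes\ell_i^{q_0\lambda_i}$, with $0\le\lambda_i<e$. The bundles $\ell_i^{q_0}$ map each stabilizer of $\cF$ to $D$. The kernel has $p$-power order, because the stabilizer is triangular.

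Set $s=|\Xi|(d+m+2)$, choose $n>d+f+s+a$, and put
$$\cE=\bigoplus_{\lambda\in\Xi}(\cE_0\otimes L_\lambda)^{\oplus n},\qquad r=\mathrm{rk}\,\cE,\qquad c=r-s,\qquad\rho=f+s-1.$$
Let $\cP\to\cF$ be the bundle of lines in $\cE$. For a geometric point $x$ of $\cP$, let $\mu(x)\subseteq D$ be the image of its stabilizer. Call $x$ {\em tame} if the stabilizer injects into $D$, and {\em wild} otherwise. The tame locus is open.

Step 2. {\it The wild points with $|\mu(x)|=u$ form a set of dimension less than $c/u$ in the coarse space.} Work in one fiber over $\cF$. By the Schur--Zassenhaus theorem, $\mu=\mu(x)$ lifts to the stabilizer of $x$. Only finitely many subgroups can occur as lifts. So $x$ is spanned by a vector $v$ in one of finitely many eigenspaces $\cE^\chi$, each of dimension $r/u$. For each $\lambda$, the vector $v$ has $n$ components in the eigenspace $\cE_0^{\chi-\lambda}$.

Suppose that these components span $\cE_0^{\chi-\lambda}$ for every $\lambda$. The kernel of the map from the stabilizer of $x$ to $D$ then acts on $\cE_0$ by scalars. It is trivial, since $\cE_0$ is faithful and contains $\cO$. So $x$ is tame. Spanning fails in codimension at least $n-a+1$. The set in question therefore has dimension at most $d+f+r/u-(n-a+2)<c/u$.

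Step 3. {\it Line bundles.} Twist $\cO_\cP(1)$ by a line bundle from the coarse space of $\cF$ to get a bundle $M$ such that a power of each $M\otimes L_\lambda$ descends to an ample bundle $A_\lambda$. For a $p$-power $q\ge q_0$, put $N_\lambda=(M\otimes L_\lambda)^q$. The stabilizer of $x$ acts on $\cO_\cP(-1)$ as on some $\ell_i\otimes L_{\lambda'}$. So it acts on $N_\lambda$ through a character of $\mu(x)$, and each character occurs for $|\Xi|/|\mu(x)|$ values of $\lambda$.

Suppose that a stabilizer acts trivially on a line bundle at $x$. We claim that, locally on the coarse space, a $p$-power of the bundle has a section not vanishing at $x$. Work \'etale-locally, with a finite flat affine cover of degree $g$. Lift a non-zero invariant vector at $x$ to a section $\sigma$ on the cover. Its characteristic polynomial at $x$ is $(T-\sigma(x))^g$. The coefficient of degree $g_p$ in $\sigma$, where $g_p$ is the $p$-part of $g$, is the required section.

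By quasi-compactness, one $p$-power $q_1$ works for all $x$ and all $M\otimes L_\lambda$. Enlarge $q_1$ if necessary. There are then arbitrarily large $p$-powers $q$ with $N_\lambda=(M\otimes L_\lambda)^{q_1}\otimes A_\lambda^j$. So for large $q$ we can choose finite-dimensional spaces $\Gamma_\lambda$ of sections of $N_\lambda$ that generate it wherever its character is trivial. We will enlarge $q$ and $\Gamma_\lambda$ below.

Take $c/|\Xi|$ general sections from each $\Gamma_\lambda$. Their vanishing at $x$ imposes $c/|\mu(x)|$ conditions. By Step 2 and Lemma~\ref{bertinilem}(i), their common zero locus contains no wild point.

Step 4. {\it A complete intersection with few singular points.} Locally on the coarse space, trivializations of the $\ell_i^{eq_0}$ present the tame locus as $[\Spec A'/D]$. Two such presentations are \'etale-locally isomorphic, by isomorphisms determined up to $D$. So the schemes $Q$ of \S\ref{hilbsec} glue, together with powers of their polarizations. We get a regular scheme $Q$, projective over the coarse space of the tame locus, with $Q_U=\cP_U$.

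The components of $\Delta$ have homogeneous local equations $t_j$. By Lemma~\ref{hilblem}, the divisors $\xi(t_j)=0$ and the toric divisors of $\Theta$ form an snc divisor on $Q$. The preimage $\Delta_Q$ of $\Delta$ is a union of some of its components. Each $N_\lambda$ is locally given by a character, so its sections $F$ induce sections $\xi(F)$ of a line bundle on $Q$. If $\xi(F)$ vanishes at a point, then $F$ vanishes at its image. Hence the common zero scheme $Q_0\subset Q$ of our $c$ sections is projective over $Y$, by Step 3.

We claim that the set where these sections fail to be transversal to $Q$ and the strata of $\Delta_Q$ has dimension less than $\rho$. Let $y\in Q$ lie over $x$, and put $\mu=\mu(x)$. Each character of $\mu$ occurs at least $r/|\mu|-1$ times in the cotangent space of the fiber of $\cP\to\cF$. The differentials of $A'$ span a subspace of codimension at most $m$ there. Indeed, a tangent vector killed by all of them is tangent to a $B$-orbit in the $B$-torsor over $\Spec A'$.

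So for each character $\chi$ we can choose $r/|\mu|-m-1$ homogeneous elements $f_{\chi i}$, of one degree lifting $\chi$, such that all the $df_{\chi i}$ and $dt_j$ are independent. Here the trivial character is lifted to $0$, and $t_j$ runs over the equations vanishing at $x$. By Lemma~\ref{bertinilem}(ii), finitely many such choices serve all $x$. After enlarging $q$ and $\Gamma_\lambda$, we may assume that $\Gamma_\lambda$ contains the $f_{\chi i}$, in some local trivialization, whenever $N_\lambda$ has character $\chi$ at $x$.

Vanishing at $y$ imposes $c$ linear conditions on our tuple of sections. Among the tuples that vanish, the non-transversal ones form a closed cone. Its codimension is at least the codimension of its intersection with any linear subspace. We use the subspace where every section is a combination of the corresponding $f_{\chi i}$. By Lemma~\ref{hilblem}, non-transversality there means that, for some $\chi$, a generic matrix with $c/|\mu|$ rows and at least $r/|\mu|-m-2$ columns has dependent rows. This has codimension at least $s/|\mu|-m-1\ge d+1$. Since $\dim Q\le d+f+r-1$, Lemma~\ref{bertinilem}(i) bounds the dimension of the bad set by $f+r-c-2=\rho-1$.

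Two more conditions can be imposed. The generic fiber of $Q_0\to Y$ is smooth and geometrically connected, by the classical Bertini theorem. Also, all fibers over $U$ have dimension $\rho$. This follows from Lemma~\ref{bertinilem}(i), because vanishing on a given curve in a fiber imposes more than $d$ conditions once $q$ and $\Gamma_\lambda$ are large.

Step 5. {\it The degree.} The generic fiber of $Q_0$ is cut out in the product of a flag variety and $\bP^{r-1}$ by $c$ equations of degree $q$ along $\bP^{r-1}$. The class of a point on a flag variety is a product of divisor classes. So there are $\rho$ line bundles with intersection number $q^c$ on this fiber. They extend to the regular scheme $Q$.

We replace them one at a time by bundles ample on $Q_0$, keeping the intersection number a $p$-power up to sign. Let $L$ be one of them, and let $\phi$ denote intersection with the others, so that $\phi(L)=\pm p^u$. Choose an ample $A$ with $\phi(A)\ne0$. For large $v$, we can solve $\alpha\phi(A)+\beta\phi(L)=\pm p^v$ in integers with $|\beta|\le|\phi(A)|$ and $\alpha$ large and positive. Then $A^\alpha\otimes L^\beta$ is ample, and it replaces $L$.

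Now cut $Q_0$ successively by general sections of large $p$-powers of these $\rho$ ample bundles, and call the result $Y'$. By Lemma~\ref{bertinilem}, it misses the bad set of Step 4, is regular, and meets $\Delta_Q$ in an snc divisor. As in Step 4, it is generically \'etale over $Y$ and finite over $U$. It is flat over $U$, being a relative complete intersection. Its degree is a power of $p$. Every component meets the complement of $\Delta_Q$, and hence dominates $Y$.

Step 6. {\it $Y'$ is connected.} Let $Q_1$ be the closure of the generic fiber after the first $\rho-1$ cuts. That fiber is a geometrically connected curve and $Y$ is normal. So the fibers of $Q_1\to Y$ are connected and have no isolated points. Choose an integral curve in a fiber $Y_x$ over $X$. Let $\Sigma$ be the closure in $(Q_1)_x$ of the fiber over its generic point. The components of $\Sigma$ are proper over $k(x)$ and have dimension at least two. They are linked by intersections of dimension at least one. So the last ample divisor meets $\Sigma$ in a connected set. Every component of $Y'$ meets this set, because it surjects onto $Y$.
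\end{proof}

\subsection{The main theorems}

\subsubsection{Proof of Theorem~\ref{mainth}}
By noetherian approximation \cite[Appendix~C]{TT}, $X$ is affine and dominant over an integral separated $\Fp$-scheme of finite type. Chow's lemma for that scheme gives a projective modification of $X$ with an ample line bundle. So we may assume that $X$ has one. After blowing up $Z$, we may also assume that $Z$ supports a Cartier divisor.

Let $U_0$ be the regular locus of $(X,Z)$, and put $Z^+=Z\cup(X\setminus U_0)$. It suffices to make the preimage of $Z^+$ snc, since the preimage of $Z$ is then a union of some of its components.

Consider the open sets $U\supseteq U_0$ that have a separable projective $p$-alteration $Y\to U$, finite and flat over $U_0$, such that $Y$ and the preimage of $Z^+$ form a regular pair. The set $U_0$ is one of them. Take a maximal one, and suppose that $U\ne X$. Let $x$ be a generic point of $X\setminus U$, and shrink $X$ so that $X\setminus U=\bar x$. Extend $Y$ to a normal projective alteration of $X$.

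If $\dim\cO_{X,x}=1$, then the pair is already regular over $x$, and hence over a neighborhood of $x$. Otherwise apply Theorem~\ref{localth}. It gives a regular stack $\cX$ over an open set $U'\supseteq U\cup\{x\}$, and we take a connected component of it. Its coarse space is not finite over $U'$, because the preimage of $\bar x$ supports a Cartier divisor while $\dim\cO_{X,x}\ge2$. Theorem~\ref{multith} now gives an alteration of $U'$ with all the required properties. In both cases the maximality of $U$ is contradicted. \qed

\subsubsection{Proof of Theorem~\ref{relth}}
Every alteration of $S$ is separated, qe and of finite dimension. Applying Theorem~\ref{mainth} to its reduced irreducible components shows that $S$ is universally $p$-resolvable. Under this hypothesis, the assertions of the theorem are those of \cite[Theorem~4.3.1(i),(ii)]{T17} for the set of primes $\{p\}$. \qed

\end{document}
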